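\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Ent}{Ent}
\title{Random shears and the sharp density threshold\\ for smooth lattice coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
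\maketitle

\begin{abstract}
We determine the volume at which a Haar--Siegel random lattice gives a smooth covering by an arbitrary convex body. Put $I(\eps)=(1+\eps)\log(1+\eps)-\eps$. For fixed $0<\eps<1$ and every convex body $K\subseteq\R^n$ of volume at least $(1+o(1))\,n\log n/I(\eps)$, with high probability every translate of $K$ contains $(1\pm\eps)\vol(K)$ lattice points. For the cube this fails with high probability below the same threshold. The upper bound extends to $\eps\ge n^{-c}$, where it is $O(\eps^{-2}n\log n)$. The best previous bound was $O(\eps^{-4}n^2)$, due to Lund~\cite{Lund}, who also showed that its quadratic order cannot be lowered through a hashing theorem for arbitrary sets. Our proof follows the relative entropy of a random affine lattice under a Brownian shear.
\end{abstract}

\section{Introduction}

\subsection{Smooth coverings by random lattices}

Let $\mu_n$ be the Haar--Siegel probability measure on lattices of covolume one in $\R^n$. For such a lattice $\Lambda$ and a convex body $K$, put
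\[
N(\Lambda,K,x)=|\Lambda\cap(K+x)|,\qquad
\eta(K,\Lambda)=\sup_x\left|\frac{N(\Lambda,K,x)}{\vol(K)}-1\right|.
\]
Following Ordentlich, Regev, and Weiss \cite{ORW}, we call the covering \textbf{$\eps$-smooth} if $\eta(K,\Lambda)<\eps$. Its density is $\vol(K)$. We ask how large the density must be for a random lattice to be $\eps$-smooth, whatever the shape of $K$. The answer involves the Poisson rate function
\[
I(\eps)=(1+\eps)\log(1+\eps)-\eps,
\]
which lies between $\eps^2/3$ and $\eps^2/2$ for $0<\eps<1$.

\subsection{Coverings, Kakeya sets, and hashing}

Ordentlich, Regev, and Weiss \cite{ORW22} used finite-field Kakeya bounds to show that a random lattice covers at density $O(n^2)$. In \cite{ORW} they obtained smooth coverings at density $O(n^3)$ from the hashing theorem of Dhar and Dvir \cite{DD}. Lund \cite{Lund} reached $O(n^2)$ by strengthening that theorem with a Furstenberg estimate of Kumar and Mon \cite{KM}.

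More is known for other point sets. Random periodic sets give $\eps$-smooth coverings at density $O(\eps^{-2}n\log(n/\eps))$ \cite[Theorem 1.7]{ORW}, by an argument that goes back to Erd\H os and Rogers \cite{ER}. Specially constructed lattices cover at density $n\log n\,(\log\log n)^{O(1)}$ by Li and Liu \cite{LL}, and at density $O(n\log n)$ by \cite{OAI}. These last two results concern covering alone, and their lattices are not Haar--Siegel random.

\subsection{The threshold and its predecessors}

\begin{theorem}[Upper bound]\label{thm:upper}
There are absolute constants $c,C,n_0>0$ such that the following holds for $n\ge n_0$ and $n^{-c}\le\eps<1$. If $K\subseteq\R^n$ is a convex body with
\begin{equation}\label{eq:main}
\vol(K)\ge\frac{n\log n+Cn\log(\eps^{-1}\log n)}{I(\eps)},
\end{equation}
then
\[
\Pr_{\Lambda\sim\mu_n}\bigl(\eta(K,\Lambda)\ge\eps\bigr)\le\exp(-n^{1/30}).
\]
\end{theorem}

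\textbf{Comparison with Lund.} Theorem~\ref{thm:upper} improves \cite[Theorem 1.7]{Lund} in the dimension, the tolerance $\eps$, and the failure probability $\Delta$. The last row below applies to every $\Delta\ge\exp(-n^{1/30})$.

\begin{center}
\begin{tabular}{@{}ll@{}}
\toprule
\textbf{Source} & \textbf{Sufficient volume}\\
\midrule
\cite[Theorem 1.2]{ORW} & $2^{66}(\eps\Delta)^{-6.5}n^3$\\
\cite[Theorem 1.7]{Lund} & $2^{52}\eps^{-4}\Delta^{-1}n^2$\\
Theorem~\ref{thm:upper}, $\eps\ge n^{-c}$ & $O(\eps^{-2}n\log n)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Lower bounds}

The leading term of \eqref{eq:main} is optimal, including its constant.

\begin{theorem}[Lower bound for the cube]\label{thm:lower}
Fix $0<\eps,\gamma<1$. If $K\subseteq\R^n$ is a cube with $\vol(K)\le(1-\gamma)\,n\log n/I(\eps)$, then $\Pr_{\Lambda\sim\mu_n}(\eta(K,\Lambda)\ge\eps)\to1$ as $n\to\infty$.
\end{theorem}

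Li and Liu \cite[Theorem 1.3]{LL} construct bodies whose lattice coverings all have density $\Omega(n\log n)$. A smooth covering is a covering, so Theorem~\ref{thm:upper} also gives the order when the lattice may be chosen freely.

\begin{corollary}[Optimal order for arbitrary lattices]
For fixed $0<\eps<1$, the least density of an $\eps$-smooth lattice covering, in the worst case over convex bodies in $\R^n$, has order $n\log n$.
\end{corollary}

We do not determine the constant in this corollary, and we do not improve the earlier bounds when $\eps<n^{-c}$.

\subsection{Passing the hashing barrier}

By \cite[Corollary 1.8]{Lund}, no hashing theorem for arbitrary sets can give $o(n^2)$ in the reduction of \cite{ORW}. We use that reduction only for a coarse estimate at volume $n^{50}$.

If bad translates are not too rare, they produce a law on affine lattices with relative entropy about $n\log n$. We apply a Brownian shear to this law while a function $f$, initially close to $\mathbf 1_K$, evolves by the heat equation. We prove that the mean of $\sum_y\log(1+\lambda f(y))$ falls, to first order, by no more than the entropy dissipated. Once $f$ is spread out, the coarse estimate evaluates the sum.

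For independently moving points this would be a single integration by parts. Lattice points move together, and we remove their correlations by conditioning on a sample of them. This adapts the pinning argument of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}. Stochastic linear deformations were used for lattice packings by Klartag \cite{Kl25}, and the splitting into horizontal and vertical coordinates is familiar from \cite{Rog59,LL}.

\subsection{Organization}

Section~\ref{sec:count} collects counting estimates for random affine lattices. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Logarithms are natural, and $n$ is always sufficiently large.

\section{Counting points of a random affine lattice}\label{sec:count}

\subsection{Conventions and inputs}

Put $d=4\lfloor n^{1/1000}\rfloor$, and let $L$ be a parameter with
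\[
(\log n)^{100}\le L\le d^{c_1}.
\]
Section~\ref{sec:upper} uses two absolute constants $a,b$. We choose $a$ large, then $b$ large, then $c_1$ small. The symbol $\Theta$ denotes a quantity at most $L^C$, with $C$ independent of $a$ and $b$. Convex sets are bounded but need not be closed.

Let $\mu$ be the law of $\Xi=\Lambda+x$, where $\Lambda\sim\mu_n$ and $x$ is uniform modulo $\Lambda$. An event is \textbf{negligible} if it is covered by polynomially many events, each of which either has $\mu$-probability at most $e^{-3nL}$, or depends only on $\Lambda$ and has probability at most $e^{-n^{1/3}}$. A probability measure $\nu=R\mu$ is \textbf{admissible} if $R\le e^{nL}$ and the law of $\Lambda$ under $\nu$ has density at most $e^{n^{1/10}}$. Under such a measure a negligible event has probability at most $e^{-n^{1/4}}$. We write $\Ent\nu=\int R\log R\,d\mu$.

Besides textbook facts about log-concave measures \cite{BGVV}, we use the following results.

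\textbf{Siegel--Rogers formula (\cite{Rog55}).} For $r<n$ and Borel $G\ge0$, the sum of $G$ over linearly independent $r$-tuples of $\Lambda$ has mean $\int G$. The same therefore holds for affinely independent $r$-tuples of $\Xi$.

\textbf{Rearrangement (\cite{BLL}).} For real $c_{ti}$, the integral $\int\prod_t\mathbf 1_\Omega(\sum_ic_{ti}y_i)\,dy_1\cdots dy_r$ does not decrease when $\Omega$ is replaced by the centered ball of equal volume.

\textbf{Kakeya estimate (\cite[Theorem 6.14]{DD}).} A subset of $\mathbb F_p^n$ that contains translates of a $\theta$-fraction of the two-dimensional subspaces has density at least $\theta(1+1/p)^{-n}$.

\textbf{Covering radius (\cite[Proposition 3.6]{ORW}).} If $\Omega$ is convex and $\vol\Omega\ge1$, then $\Lambda+32\Omega=\R^n$ outside an event of probability $3\cdot2^{-n}$.

\textbf{Poisson approximation (\cite[Theorem 1.2]{Kl26}).} If $S\cap(-S)=\emptyset$ and $\vol S<cn$, then $\Lambda\cap S$ is within $Ce^{-c'n}$ in total variation of a Poisson process of intensity one. Averaging over distant translates gives the same for $\Xi\cap S$, for every bounded $S$ with $\vol S<cn$.

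\textbf{Concentration (\cite{Kl23}).} Let $Y$ be isotropic and log-concave in dimension at most $n$. Its density is at most $(C\log n)^n$, and $\Pr(|g(Y)-\E g(Y)|\ge t)\le Ce^{-ct/\log n}$ for every $1$-Lipschitz $g$.

\textbf{Euclidean sections (\cite{FLM}).} Every $n$-dimensional subspace of $L_1$ has a subspace of dimension at least $cn$ that is $2$-isomorphic to a Euclidean space.

\subsection{A coarse smoothness estimate}

We first rerun the argument of \cite{DD,ORW,Lund} to obtain a much smaller failure probability at a much larger volume.

\begin{lemma}[Coarse smoothness]\label{lem:coarse}
If $\Omega$ is convex and $\vol\Omega\le e^{n^{1/10}}$, then outside a negligible event
\[
\bigl||\Xi\cap\Omega|-\vol\Omega\bigr|\le n^{-1/10}\vol\Omega+3n^{50}.
\]
\end{lemma}

\begin{proof}
Cut $\Omega$ into parallel slabs of volume $W=n^{50}$ and enlarge the last one. It suffices to show that $\Pr(\eta(\Omega,\Lambda)\ge\eta)\le e^{-\sqrt n}$ when $\vol\Omega=W$ and $\eta=n^{-1/10}$.

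Take a prime $p\in[n^3,2n^3]$. The pairs $\Lambda'\subset\Lambda$ with $\Lambda/\Lambda'\cong\mathbb F_p^2$ form a homogeneous space. Under its invariant measure both lattices are Haar distributed, and each is uniform given the other. Outside an event of probability $e^{-cn}$, no nonzero vector of $p\Lambda$ lies in $\Omega-\Omega$, and $\Lambda'+32\Omega=\R^n$.

Suppose $N=N(\Lambda,\Omega,x)\ge(1+\eta)W$. Given $\Lambda$, two of these $N$ points share a coset of $\Lambda'$ with probability at most $p^{-2}$. The $p^2$ coset counts $N_i$ thus satisfy $\E\sum_i(N_i-N/p^2)^2\le N$. With probability at least $1/2$ they are all at least $(1+\eta/2)W/p^2$.

Put $\Omega^\pm=(1\pm32/p)\Omega$. For every $z$ there is $x'\in z+p^{-1}\Lambda'$ with $\Omega+x\subseteq\Omega^++x'$. Hence the set of $x'\in(z+p^{-1}\Lambda')/\Lambda'$ with
\begin{equation}\label{eq:dev}
N(\Lambda',\Omega^+,x')\ge(1+\eta/2)W/p^2
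\end{equation}
contains a translate of the plane $\Lambda/\Lambda'$. Apply the Kakeya estimate for fixed $\Lambda'$ and $z$, and then average over both. The probability that such an $x$ exists is at most $O(e^{-cn})$ plus four times the probability of \eqref{eq:dev} for uniform $x'$. Cut $\Omega^+$ into pieces of volume about $cnp^2$. Poisson approximation on each piece bounds the latter probability by $e^{-c\eta^2n}$. Downward deviations are treated in the same way, with $\Omega^-$.
\end{proof}

\subsection{Affine dependencies}

The Siegel--Rogers formula sees only independent tuples. Convexity limits the dependent ones.

\begin{lemma}[Few dependencies]\label{lem:rank}
Let $\Omega$ be convex with $\vol\Omega\le e^u$, where $\log^3n\le u\le\sqrt n$. Outside an event of $\mu_n$-probability $e^{-n}$, the following holds for every translate $\Xi$ of $\Lambda$ and $\cP=\Xi\cap\Omega$.
\begin{enumerate}
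\item[(i)] Any $r\le n/u$ affinely independent points of $\cP$ generate an affine lattice of index at most $Cr^2$ in the part of $\Xi$ in their affine span.
\item[(ii)] There is $\cP_0\subseteq\cP$ with $|\cP_0|\le\log^6n$ such that each \textbf{class} $\cP\cap\aff(\cP_0\cup\{y\})$, $y\in\cP$, has at most $\log^{13}n$ points. If $\cA\subseteq\cP$ and $|\cA|\le n/(2u)$, then $\cP\cap\aff\cA$ is covered by the classes of the points of $\cA$ and $\log^7n$ further classes.
\end{enumerate}
In particular $|\cP\cap\aff\cA|\le|\cA|\log^{21}n$ for such $\cA$.
\end{lemma}

\begin{proof}
Fix $2\le r\le n/u$ and vectors $c_1,\dots,c_k\in\R^r$, each with coordinate sum one. Let $p(c)$ be the probability that all points $\sum_ic_{ti}y_i$ lie in $\Omega$ when the $y_i$ are independent and uniform in $\Omega$. A configuration in $\Omega$ stays in $(1+1/r)\Omega$ under translation by any vector of $\Omega/r$. So the difference vectors $(y_i-y_1)_{i\ge2}$ of such configurations fill a set of volume at most
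\begin{equation}\label{eq:diff}
r^n(1+1/r)^{nr}(\vol\Omega)^{r-1}p(c)\le(e^2r)^np(c).
\end{equation}

Take $k=0$. There are at most $q^r$ ways to embed a lattice of rank $r-1$ with index $q$, and each has weight $q^{-n}$ in the Siegel--Rogers formula. An index above $q_r=(e^4r)^2$ therefore occurs with probability at most $(e^2r)^n\sum_{q>q_r}q^{r-n}\le e^{-2n}$. This proves (i). By Cramer's rule, the barycentric coordinates of points of $\cP$ in the span have a common denominator, and numerators, of size at most $q_r$.

Call a sequence of such points a \emph{chain} if each barycentric vector $c_t$ has distance at least $\sqrt2$ from the linear span of its predecessors. By rearrangement we may bound $p(c)$ using the ball of radius $\sqrt n$, whose uniform density is at most $n$ times the standard Gaussian density. For a chain of length $k$ and standard Gaussian vectors $G_i$,
\[
p(c)\le n^r\,\E\exp\Bigl(\tfrac14\sum_t\bigl(n-|\textstyle\sum_ic_{ti}G_i|^2\bigr)\Bigr)
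=n^re^{nk/4}\det\bigl(\Id+\tfrac12(\langle c_t,c_{t'}\rangle)\bigr)^{-n/2}.
\]
The determinant is at least $2^k$, so $p(c)\le n^re^{-nk/11}$. There are at most $(3q_r)^{rk+1}=e^{o(nk)}$ coefficient arrays. By \eqref{eq:diff}, chains of length $k_r=\lceil C\log r\rceil$ occur with probability at most $e^{-2n}$. Exclude these events for all $r$. The rest of the proof is deterministic.

Consider a basis of $r$ points of $\cP$ and $s_r=\lceil C'\log^2r\rceil$ further points of $\cP$ in its span. Their vectors $c_t$ lie within $\sqrt2$ of the span $F$ of a maximal chain, and $\dim F<k_r$. The $2^{s_r}$ subset sums fall into at most $q_r$ classes modulo $\mathbb Z^r$, and their projections to $F$ fall into $e^{O(\log^2r)}$ cells of diameter one. For large $C'$ two subset sums agree in both respects. Their difference is an integer vector of length at most $2s_r$. Hence
\begin{equation}\label{eq:short}
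\text{any $r+s_r$ points of $\cP$ of rank $r$ include a dependent set of at most $5s_r^2$ points.}
\end{equation}

Identify $y$ with $(y,1)$, so that affine dependence becomes linear dependence. Fix $r$ larger than a suitable constant and start with the subspace $E=0$. While some set of between $3$ and $5s_r^2$ points is minimally dependent modulo $E$, add it to $E$. Solve its relation for the point whose coefficient is least in absolute value, and put the other points into the basis. The solved point has at least two new coordinates of absolute value at least one, so the solved points form a chain. The process therefore stops within $k_r$ steps, with $\dim E\le C\log^5r$.

Choose one representative outside $E$ from each class of points parallel modulo $E$. Any $5s_r^2$ representatives are independent. By \eqref{eq:short}, a set of representatives of rank $r'\le r$ has fewer than $r'+s_r$ members. If $h(r)$ is the largest size of a subset of $\cP$ of rank at most $r$, it follows that $h(r)\le(r+s_r)\,h(C\log^5r)$. Also $h(r)\le(2q_r+1)^r$, so induction gives $h(r)\le Cr^2$.

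For (ii), take $r=\lfloor n/u\rfloor$ and let $\cP_0$ be the basis of $E$. Each class has at most $h(\dim E+1)$ points. If $\cA\setminus E$ meets $j$ classes, the representatives of the classes meeting $\aff\cA\setminus E$ have rank at most $j+\dim E$. They number less than $j+\dim E+s_r$.
\end{proof}

A set of tiny volume captures few new points, even if it is chosen after many points have been seen. The symbol $*$ below is a blank entry.

\begin{lemma}[Small sets]\label{lem:small}
Let $\Omega,u$ be as in Lemma~\ref{lem:rank}. Let $T(Z)\subseteq\Omega$ be a Borel family of sets of volume at most $e^{-v}$, indexed by sequences $Z$ in $\Omega\cup\{*\}$ of length at most $n/(4u)$. Put $k=\lceil5nL/v\rceil$ and suppose $k\le n/(4u)$. Outside a negligible event, for every such sequence in $\cP\cup\{*\}$, the set $\Xi\cap T(Z)$ lies in the affine span of $Z$ and at most $k$ points of $\cP$.

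In particular, if $\vol\Omega\le e^L$ and $T\subseteq\Omega$ is a fixed set with $\vol T\le e^{-L^3}$, then
\begin{equation}\label{eq:small}
|\Xi\cap T|\le n/L
\end{equation}
outside the event of Lemma~\ref{lem:rank} and an event of $\mu$-probability $e^{-3nL}$.
\end{lemma}

\begin{proof}
Extract an affine basis from $Z$. Given this basis, Lemma~\ref{lem:rank} leaves $n^{O(n/u)}$ possibilities for the part of $\Xi$ in its span, each with at most $n^2$ points in $\Omega$. So $Z$ belongs to a list of at most $e^n$ sequences that depends only on the basis. If the conclusion fails, the basis extends to an independent tuple by $k$ points of $T(Z)$. The expected number of such tuples and list entries is at most $ne^{2n}e^{-kv}\le e^{-3nL}$. For \eqref{eq:small}, take $u=L$ and $v=L^3$, and use the last assertion of Lemma~\ref{lem:rank}.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

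\subsection{Gaussian smoothing of the body}

Let $K$ be convex with centroid $0$ and volume $V\in[1/2,2nL]$. Choose the inner product in which a uniform point $Y\in K$ has identity covariance; $\vol$ keeps its original normalization. Then $K$ contains the unit ball and lies in the ball of radius $n+1$.

Let $\|z\|$ be minus the right derivative at $t=0$ of $\vol(K\cap(K+tz))/V$. By Cauchy's projection formula this is the norm of a subspace of $L_1$. The slicewise bound and log-concavity give
\begin{equation}\label{eq:cov}
1-\|z\|\le\vol(K\cap(K+z))/V\le e^{-\|z\|},
\end{equation}
and the two balls give $|z|/(2n+2)\le\|z\|\le n|z|$. Choose a $d$-dimensional subspace $H$ with a Euclidean norm $|\cdot|_H$ such that $|z|_H\le\sqrt d\,\|z\|\le2|z|_H$ on $H$. Write $y=y_h+y_v$ with $y_h\in H$ and $y_v\in H^\perp$, and put
\[
\bar y=\frac{y_v}{(1+n^{-1/10})\sqrt{n-d}},\qquad s=L^8,\qquad u=2L^{10}.
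\]
Fix a convex set $T\subseteq H^\perp$ on which $|\bar y|\le1$. For a centered Gaussian vector $G$ in $(H,|\cdot|_H)$ with covariance $n^{-40}\Id\le\Sigma\le2s\,\Id$, define
\[
f(y)=\mathbf 1_T(y_v)\Pr(y+G\in K),\qquad \ell=1+\log(1/f),\qquad \Omega=\{f\ge e^{-L^{10}}\}.
\]
The function $f$ is log-concave, and $\int f$ does not depend on $\Sigma$. Thus $\Omega$ is convex and $\vol\Omega\le e^u$. We keep the notation $\cP=\Xi\cap\Omega$.

We record four volume bounds. The set $\{f\ge e^{-2n^2}\}$ satisfies $|y_h|_H\le2n^3$. It lies in the cylinder $\mathcal Z$ over the vertical projection of $K$ given by $|y_h|_H\le n^4$. The Rogers--Shephard inequality for sections and projections gives $\vol\mathcal Z\le e^{d^2}$. The density bound for $Y$ gives
\begin{equation}\label{eq:D}
\vol\cD(r)\le(Lr/\sqrt n)^{n-d},\qquad\text{where }\cD(r)=\{z:|z_v|\le r,\ |z_h|_H\le n^{10}\}.
\end{equation}
Since $\mathbf 1_\Omega\le e^{L^{10}}f$, vertical marginals on $\Omega$ are at most $e^u$ times the law of $Y_v$. Hence, for a unit vector $e\in H^\perp$ and an orthogonal projection $\Pi$ of corank $j\le n/2$ in $H^\perp$,
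\begin{gather}
\vol\{y\in\Omega:|\langle y_v,e\rangle|\ge t\}\le Ce^{u-ct},\label{eq:psi}\\
\vol\{y\in\Omega:|\Pi\bar y|^2<1-j/(n-d)-4n^{-1/10}\}\le e^{-n^{1/3}}.\label{eq:shell}
\end{gather}

\begin{lemma}[Tails and dilution]\label{lem:tail}
Outside a negligible event, $\sum_{y\in\Xi\setminus\Omega}f\ell^8\le n^{-1000}$. If at least half the eigenvalues of $\Sigma$ exceed $s$, then also
\[
\sum_{y\in\Xi}f=\int f+O(n/L),\qquad\sum_{y\in\Xi}f^2=O(n/L).
\]
\end{lemma}

\begin{proof}
Let $\tilde f$ be $f$ without the factor $\mathbf 1_T$. By Pr\'ekopa's theorem, $e^{-t}\vol\{\tilde f\ge e^{-t}\}/V$ is a log-concave probability density on $t\ge0$. Its mean is $1+h(Y+G)-h(Y)$, where $h$ is differential entropy. For $\Sigma=\Id/64$, \eqref{eq:cov} shows that $\tilde f\ge1/2$ on half of $K$. The density then gives mass at least $1/8$ to $[0,\log4]$, so its mean is $O(1)$. The entropy gain is monotone and subadditive in $\Sigma$, so the mean is always $O(s)$. Log-concavity yields
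\begin{equation}\label{eq:level}
e^{-k}\vol\{f\ge e^{-k}\}\le Ve^{1-ck/s}.
\end{equation}
Apply Lemma~\ref{lem:coarse} to these level sets for integers $k\le n^2$. For the points with $f<e^{-n^2}$, use \eqref{eq:level} and Markov's inequality under $\mu$. Summing over $k$ proves the first assertion.

Under the eigenvalue hypothesis, the difference of two independent copies of $G$ has $\|\cdot\|\ge c\sqrt s$ outside an event of probability $e^{-cd}$. By \eqref{eq:cov}, $\int f^2\le Ve^{-cL^4}$. The convex set $\{f\ge n^{-60}\}$ thus has volume at most $e^{-L^3}$, and by \eqref{eq:small} it contains at most $n/L$ points. For the levels between $e^{-L^{10}}$ and $n^{-60}$, apply Lemma~\ref{lem:coarse} along a geometric progression of ratio $1+1/n$ and integrate. Lower levels contribute $o(1)$, by \eqref{eq:level} and the first assertion.
\end{proof}

Call distinct $y,z\in\cP$ \textbf{antipodal} if $|\bar y+\bar z|\le n^{-1/40}$. Such pairs cannot be ruled out: for a symmetric body they occur whenever $2x\in\Lambda$. We write $|\cdot|$ also for the Hilbert--Schmidt norm.

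\begin{lemma}[Vertical geometry]\label{lem:vert}
Outside a negligible event the following hold.
\begin{enumerate}
\item[(i)] All antipodal pairs have the same sum. If $\cA\subseteq\cP$ and $|\cA|\le n/(2u)$, then $\aff\cA$ contains at most $n^{4/5}$ points of $\cP$ besides the points of $\cA$ and their antipodes.
\item[(ii)] For all weights $w(y)\in[0,1]$ and all vectors $\xi(y)$ of length at most one in a Euclidean space,
\[
\Bigl|\sum_{y\in\cP}w(y)\,\xi(y)\otimes\bar y\Bigr|\le\frac{\Theta}{\sqrt n}\Bigl(n+\sum_{y\in\cP}w(y)\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:D} we may assume that $\Lambda$ has no nonzero vector in $\cD(3n^{19/40})$. Then antipodal pairs have a common sum, and distinct points satisfy $|\bar y-\bar z|>n^{-1/40}$. Let $\Pi$ project onto the complement of the span of $\{\bar y:y\in\cP_0\}$. By \eqref{eq:shell} and Lemmas~\ref{lem:small} and~\ref{lem:rank}, at most $n^{3/4}$ points have $|\Pi\bar y|^2<1-5n^{-1/10}$. If two other points lie in one class, then $\Pi\bar y$ and $\Pi\bar z$ are parallel and of length nearly one. So $|\bar y\pm\bar z|\le7n^{-1/20}$ for some sign, and the points are antipodal. Now Lemma~\ref{lem:rank}(ii) gives (i).

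For a unit vector $e$, the $k$-tuples in $\Omega$ with $\sum_i|\langle(y_i)_v,e\rangle|\ge t$ have volume at most $(Ce^{u})^ke^{-ct}$, by \eqref{eq:psi} and an exponential moment. Take $t=CnL$ and a net of $5^n$ directions. Outside a negligible event, every independent set of at most $n/(2u)$ points has $\sum|\langle\bar y,e\rangle|\le CL\sqrt n$ for all $e$. By Lemma~\ref{lem:rank}, any $n/(2u)$ points split into $\log^{23}n$ independent sets. Summing over the level sets of $w$ proves (ii) for $\xi=\pm1$. Grothendieck's inequality for the Gram matrix of the vectors $w(y)\bar y$ gives the general case.
\end{proof}

\subsection{Integration by parts}\label{sec:ibp}

Take Euclidean coordinates on $H$ in which $\Id\le\Sigma\le2\,\Id$, and fix a subspace $P\subseteq H$. On functions of $y$, the operators $\nabla$ and $\Delta$ act along $P$. Since $f$ is the Gaussian measure of a translate of a convex set,
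\[
|\nabla\log f|^2\le2\ell,\qquad-\Id\le\nabla^2\log f\le0.
\]
Fix a nonzero $\lambda\in[-1/2,1]$, and put $w=|\log(1+\lambda f)|$ and $\xi=\nabla w/w$. All sums are over points with $f>0$. We have $w\le\min(1,2f)$ and
\begin{equation}\label{eq:der}
|\xi|^2\le C\ell,\qquad\Delta w\le Cw\ell,\qquad|\Delta w|\le Cw(d+\ell).
\end{equation}
A linear map $A:H^\perp\to P$ defines the shear $g_A(y)=y+A\bar y$, which preserves $\mu$. On functions of $\Xi$, $\nabla$ is the gradient in $A$ at $A=0$. Put
\[
M=nL^3,\qquad S=\sum_{y\in\Xi}w(y),\qquad\Gamma=\frac{M^2}{(M+S)^2},\qquad
\sigma=\frac\Gamma M\sum_{y\in\Xi}w(y)\delta_y,\qquad Q=\int_\Omega\xi\otimes\xi\,d\sigma.
\]
Thus $\nabla S=\sum w\,\xi\otimes\bar y$, and $\sigma$ has mass at most $1/4$ and atoms at most $1/M$.

Expectations below refer to an admissible $\nu$. The measure $(M+S)^{-1}\sum w\delta_y$ has mass at most one. By Lemma~\ref{lem:tail}, and \eqref{eq:level} for $\ell>n^2$, its integral of $\ell^8$ outside $\Omega$ has expectation at most $n^{-900}$. Points outside $\Omega$ and negligible events therefore contribute $O(n^{-50})$ to every estimate below, and we do not display these contributions. For example, Lemma~\ref{lem:vert}(ii) gives
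\begin{equation}\label{eq:W}
\E W^2\le\Theta/n,\qquad\text{where }W=|\nabla S|/(M+S).
\end{equation}

The next proposition is the main estimate. It has the form that it would have for independently moving points.

\begin{proposition}[Fisher information bound]\label{prop:ibp}
Let $\nu=R\mu$ be admissible, with $R$ smooth along shears and $|\nabla R|^2/R$ bounded. Put $\cS=\nabla\log R$, $\cI=\E|\cS|^2$, and $J=\E\,\Gamma\sum|\nabla w|^2$. Suppose that
\begin{enumerate}
\item[(A)] $\E|Q|^2\le d^{-1/2}$;
\item[(B)] with probability $1-n^{-100}$, the set $\cP$ has at most $nL^{-b}$ antipodal pairs.
\end{enumerate}
Then
\[
\Bigl|\E\,\Gamma\sum_{y\in\Xi}\frac{1+|\bar y|^2}2\,\Delta w\Bigr|\le\frac J2+\Bigl(1+\frac2L\Bigr)\frac\cI2+\frac{Cn}L.
\]
\end{proposition}

Given $\Xi$, draw independent \textbf{pins} $Z_1,Z_2,\dots$ from $\sigma$, assigning the missing mass to $*$. Let $m=\lfloor nL^{-a}\rfloor$ and $\cF_j=\sigma(Z_1,\dots,Z_j)$. Let $\Pi_j$ project $H^\perp$ onto the complement of the span of $\bar Z_1,\dots,\bar Z_j$. Define
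\[
v_j(y)=\xi(y)\otimes\Pi_j\bar y,\qquad X_j=\int v_j\,d\sigma=\frac\Gamma M\,\nabla S\,\Pi_j,\qquad Y_j=X_j-\E[X_j\mid\cF_j],
\]
with $v_j(*)=0$. We write $\operatorname{avg}$ for the average over $0\le j<m$.

Shears that fix the pins allow us to subtract the conditional mean at almost no cost.

\begin{claim}[Pinned identity]\label{clm:ward}
For $j<m$,
\[
\E\,\Gamma\sum|\Pi_j\bar y|^2\Delta w=-M\,\E\langle Y_j,\cS\rangle+O(n/L).
\]
\end{claim}

\begin{proof}
Give the tuples $(\Xi,Z_1,\dots,Z_j)$ the measure formed from $\mu$ and counting measure on $(\Xi\cup\{*\})^j$. Shears preserve this measure and the vectors $\bar Z_i$. After disintegrating over these vectors, we may integrate by parts in all directions $A$ with $A=A\Pi_j$. These shears fix the pins, and hence also $\E[X_j\mid\cF_j]$. If $p$ is the conditional probability of the pins given $\Xi$, we obtain
\[
0=\E\Bigl[\frac\Gamma M\sum|\Pi_j\bar y|^2\Delta w+\frac1M\langle\nabla\Gamma,\nabla S\,\Pi_j\rangle+\langle Y_j,\cS+\nabla\log p\rangle\Bigr].
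\]
The second term is at most $2W^2$ in absolute value, and $|X_j|\le W$. Each factor of $p$ is $\Gamma w(Z_i)/M$ or $1-MS/(M+S)^2$, so $|(\nabla\log p)\Pi_j|\le2jW$. By \eqref{eq:W}, the total error after multiplying by $M$ is $\Theta m$. This is at most $n/L$ when $a$ is large.
\end{proof}

Let $\sigma_j=\E[\sigma\mid\cF_j]$, and choose Borel versions of the Lebesgue decompositions of these measures. Put $B=\exp(L^b)$. Obtain $G_j$ from $\Omega$ by deleting, for each $i\le j$, the pin $Z_i$, a null set carrying the singular part of $\sigma_i$, and the points where the density of $\sigma_i$ exceeds $B$. The sets $G_j$ decrease, and $\vol(\Omega\setminus G_j)\le n/B$ for $j\le m$.

Apply Lemma~\ref{lem:small} with $v=L^b/2$, followed by Lemma~\ref{lem:vert}(i) and (B). They show that $\cP\setminus G_j$ has $O(nL^{1-b})$ points other than $Z_1,\dots,Z_j$. Consequently
\begin{equation}\label{eq:exc}
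\Pr\bigl(Z_{j+1}\notin G_j\cup\{*,Z_1,\dots,Z_j\}\bigr)\le L^{-b}\qquad(j\le m).
\end{equation}
Write $Y_j=Y_j^{\rm in}+Y_j^{\rm out}$, by splitting $v_j$ into its parts on and off $G_j$.

The outer part is small because each pin reveals little about $\cS$.

\begin{claim}[Outer part]\label{clm:out}
$M\operatorname{avg}|\E\langle Y_j^{\rm out},\cS\rangle|\le\sqrt{n\cI}/L$.
\end{claim}

\begin{proof}
Put $\cS_j=\E[\cS\mid\cF_j]$. Then
\[
\E\langle Y_j^{\rm out},\cS\rangle=\E\bigl\langle(v_j\mathbf 1_{G_j^c})(Z_{j+1}),\,\cS_{j+1}-\cS_j\bigr\rangle.
\]
As $v_j$ vanishes at $Z_1,\dots,Z_j$, the first factor has mean square at most $\Theta L^{-b}$ by \eqref{eq:exc}. The martingale increments have total mean square at most $\cI$. The left side of the claim is thus at most $M\sqrt{\Theta L^{-b}\cI/m}$, which suffices when $b$ is large.
\end{proof}

For the inner part, only the diagonal term survives.

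\begin{claim}[Inner part]\label{clm:in}
$M^2\operatorname{avg}\E|Y_j^{\rm in}|^2\le J+n/L^2$.
\end{claim}

\begin{proof}
Write $Z=Z_{j+1}$ and $k(y)=\mathbf 1_{G_j}(Z)\langle v_j(Z),v_j(y)\rangle$. Let $g_j\le B$ be the density of the restriction of $\sigma_j$ to $G_j$, and put $D_j=G_j\setminus G_{j+1}$. The pins are conditionally independent given $\Xi$, so
\begin{equation}\label{eq:split}
\E|Y_j^{\rm in}|^2=\E\int_{G_j}k\,d(\sigma_{j+1}-\sigma_j)
=\E\bigl[(k\mathbf 1_{D_j})(Z_{m+1})\bigr]+\E\int k\,(g_{j+1}-g_j)\,dy.
\end{equation}

In the first term, the event $Z_{m+1}=Z$ contributes at most $J/M^2$. The events $\{Z_{m+1}\in D_j,\ Z_{m+1}\ne Z_{j+1}\}$ are disjoint as $j$ varies. On each of them, $Z_{m+1}$ differs from all of $Z_1,\dots,Z_m$ with conditional probability at least $1-m/M\ge1/2$. By \eqref{eq:exc} with $j=m$, their probabilities sum to at most $2L^{-b}$. Their average contribution is therefore at most $\Theta L^{-b}/m$.

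For almost every $y$, the sequence $g_j(y)$ is a supermartingale in $[0,B]$. The function $\Psi(t)=t\log(eB/t)$ is nonnegative and increasing there, and
\[
\Psi(t')\le\Psi(t)+\Psi'(t)(t'-t)-(\sqrt{t'}-\sqrt t)^2.
\]
Telescoping and Jensen's inequality give
\begin{equation}\label{eq:hell}
\sum_{j<m}\E\int(\sqrt{g_{j+1}}-\sqrt{g_j})^2\le\int\Psi(g_0)\le\log(eBe^u)\le2L^b.
\end{equation}
Given $\cF_j$, the point $Z$ has density at most $B$ on $G_j$, and $g_{j+1}+g_j\le2B$. By \eqref{eq:psi}, the pairs $(Z,y)$ with $|\langle\Pi_j\bar Z,\bar y\rangle|\ge L^{b+1}/\sqrt n$ have mass at most $n^{-100}$. The mean of $\langle\xi(Z),\xi(y)\rangle^2$ over $\Omega^2$ is $\E|Q|^2$ when $y$ is drawn from $\sigma_{j+1}$. It is $\E|\E[Q\mid\cF_j]|^2\le\E|Q|^2$ when $y$ is drawn from $\sigma_j$. Thus (A) gives
\[
\E\int k^2(g_{j+1}+g_j)\le3L^{2b+2}n^{-1}d^{-1/2}.
\]
By Cauchy--Schwarz and \eqref{eq:hell}, the last term of \eqref{eq:split} has average at most $CL^{3b/2+1}(mn)^{-1/2}d^{-1/4}$. After multiplication by $M^2$, the two errors total $\Theta n(L^{a-b}+L^{a+2b}d^{-1/4})$. This is at most $n/L^2$ by the order in which $a,b,c_1$ were chosen.
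\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:ibp}]
Put $\beta(y)=\operatorname{avg}\E[|\Pi_j\bar y|^2\mid\Xi]$, and let $A_0=|\E\,\Gamma\sum\beta\Delta w|$ and $A_1=\E\,\Gamma\sum|\Delta w|$. The three claims give
\begin{equation}\label{eq:A0}
A_0\le\sqrt\cI\,\bigl(\sqrt J+2\sqrt n/L\bigr)+Cn/L.
\end{equation}
By \eqref{eq:shell} and Lemmas~\ref{lem:small} and~\ref{lem:vert}, the bound $|\Pi_j\bar y|^2\ge1-2L^{-a}$ holds on $\cP$ except at the pins, their antipodes, and $2n^{4/5}$ further points. Given $\Xi$, a particular point is a pin or the antipode of a pin with probability at most $2m/M\le L^{-a}$. Using \eqref{eq:der} for the further points, we get
\begin{equation}\label{eq:beta}
\E\,\Gamma\sum(1-\beta)|\Delta w|\le3L^{-a}A_1+n^{9/10}.
\end{equation}
The one-sided bound in \eqref{eq:der} gives $A_1\le|\E\,\Gamma\sum\Delta w|+\Theta n$. With \eqref{eq:beta}, this yields $A_1\le2A_0+\Theta n$. Since $\beta\le(1+|\bar y|^2)/2\le1$, the quantity to be estimated is at most $(1+6L^{-a})A_0+n/L$. Insert \eqref{eq:A0} and apply the arithmetic--geometric mean inequality.
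\end{proof}

\subsection{The flow}

Put $U=\operatorname{sign}(\lambda)\,MS/(M+S)$, a bounded version of $\sum\log(1+\lambda f)$. Let $\rho=L^{2b}$. Note that $\Xi+\Xi=\Lambda+2x$ has law $\mu$ whenever $\Xi$ does.

\begin{proposition}[Entropy inequality]\label{prop:flow}
Let $\nu_0$ have density at most $e^{nL/2}$, and let its lattice marginal have density at most $e^{n^{1/20}}$. Suppose that, almost surely, no $z\in(\Xi+\Xi)\cap\cD(\rho)$ has $z_v\in T+T$. Then, for $\Sigma=n^{-40}\Id$,
\[
\E_{\nu_0}U\le\lambda\int f+(1+2/L)(\Ent\nu_0-E_*)+O(n).
\]
We may always take $E_*=0$. If $\Xi+\Xi$ almost surely meets $\cD(\rho)$, we may take $E_*=\frac12n\log n-Cn\log L$.
\end{proposition}

\begin{proof}
We change $(\nu,\Sigma)$ in steps and follow the quantity $\Phi=\E_\nu U-(1+2/L)\Ent\nu$. We stop when at least half the eigenvalues of $\Sigma$ exceed $s$. Until then, let $E$ be the span of the eigenvectors with eigenvalue at most $s$, so that $\dim E\ge d/2$. At the start of each step, rescale the coordinates on $H$ by $\Sigma^{-1/2}$.

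\emph{Choosing directions.} The matrix $Q$ formed with all directions of $H$ has trace at most $\Theta$. For each $\Xi$ there is thus a subspace $P\subseteq E$ of dimension $d/4$ on which its operator norm is at most $\Theta/d$. We may choose $P$ from a fixed $1/d$-net of size at most $e^{d^3}$. The matrix $Q$ formed with $P$ then has $|Q|^2\le\Theta/d$.

Conditioning $\nu$ on the choice of $P$ raises the entropy by at most $d^3$ on average. We have $|U|\le M$ and $|\Phi|\le n^2$, and the choices of probability below $e^{-2d^3}$ have total probability at most $e^{-d^3}$. So some choice of probability at least $e^{-2d^3}$ lowers $\Phi$ by at most $3d^3$. Condition on it.

\emph{Shearing.} Let $A_t$ be a standard Brownian motion in the space of linear maps $H^\perp\to P$, independent of $\Xi$. For $0\le t\le\delta=d^{-30}$, let $\nu_t$ be the law of $g_{A_t}\Xi$. Let $\Sigma_t=\Id+tP$, where $P$ also denotes the orthogonal projection.

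In the original coordinates this keeps $\Sigma\le2s\,\Id$ and multiplies $\det\Sigma$ by $(1+\delta)^{d/4}$. Hence there are $O(\delta^{-1}\log n)\le d^{31}$ steps, of total duration $O(\log n)$. All the conditioning together is on an event of probability at least $e^{-2d^{34}}\ge e^{-n^{1/20}}$. Shears preserve $\mu$ and $\mu_n$, so every measure that occurs is admissible. At any given time, the accumulated shear satisfies $|A\bar y|_H\le n|\bar y|$ for all $y$, outside an event of probability $e^{-n/2}$.

\emph{Hypothesis (A).} By Lemma~\ref{lem:coarse}, $|\Xi\cap\mathcal Z|\le e^{2d^2}$ at the start of the step. So, outside an event of probability $n^{-100}$, each of these points has moved by at most $d^{-13}$ at time $t$, in the rescaled coordinates. They include all points that lie in $\Omega$ at time $0$ or at time $t$. Where $\ell\le d$, the derivatives of $\log f$ and $\nabla\log f$ in $y$ and $t$ are $O(d^2)$. Indeed, they are cumulants of degree at most three of a Gaussian vector conditioned on an event of probability $f$. Thus $\log w$ and $\xi$ change by $O(d^{-10})$ at the points in question. Lemma~\ref{lem:tail} at both times handles all other points, and those that cross the boundary of $\Omega$. It follows that $|Q|$ changes by $O(1/d)$, which gives (A).

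\emph{Hypothesis (B).} The antipodal pairs at time $t$ have a common sum $z$, with $z_v\in T+T$ and $|z_h|_H\le4n^3$. Undoing the accumulated shear and using the hypothesis on $\nu_0$ gives $|z_v|>\rho$. If there are $k\le n$ such pairs, then Lemma~\ref{lem:vert}(ii) with $\xi=1$ gives $k\rho\le\Theta n$. Applied to $\lceil nL^{-b}\rceil$ pairs this is a contradiction, so (B) holds.

\emph{The change in $\Phi$.} The density of $\nu_t$ is the Gaussian average of a bounded function along shears. For $t>0$ it has the regularity required in Proposition~\ref{prop:ibp}, and it solves the heat equation along shears. De Bruijn's identity gives
\[
\Ent\nu_{t=0}-\Ent\nu_{t=\delta}\ge\frac12\int_0^\delta\cI\,dt.
\]
Also $\partial_tf=\frac12\Delta f$, so $\phi=\log(1+\lambda f)$ satisfies $\partial_t\phi=\frac12\Delta\phi+\frac12|\nabla\phi|^2$. By It\^o's formula, \eqref{eq:W}, and Proposition~\ref{prop:ibp},
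\[
\frac d{dt}\E_{\nu_t}U
=\E\,\Gamma\sum\frac{1+|\bar y|^2}2\Delta\phi+\frac J2+O(M\,\E W^2)
\ge-\Bigl(1+\frac2L\Bigr)\frac\cI2-\frac{Cn}L.
\]
Over all steps, $\Phi$ therefore falls by at most $3d^{34}+O(n\log n/L)=O(n)$.

At the end, Lemma~\ref{lem:tail} gives $\E U=\lambda\int f+O(n/L)$, and the entropy is nonnegative. If $\Xi+\Xi$ initially meets $\cD(\rho)$, then it finally meets $2\cD(\rho)$ with probability at least $1-e^{-n/2}$. By \eqref{eq:D}, that event has $\mu$-probability at most $(4L\rho/\sqrt n)^{n-d}$. The final entropy is then at least $\frac12n\log n-Cn\log L$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:upper}}

Take $L=(\eps^{-1}\log n)^{100}$, which is allowed when $c$ is small. Let $K_0$ be convex with centroid $0$ and volume $V_0\in[1,nL]$. Suppose that, with probability at least $e^{-n^{1/21}}$, some $x$ has $N(\Lambda,K_0,x)\ge(1+\eps)V_0$. We call this the upper case. The lower case is the same assumption with $N(\Lambda,K_0,x)\le(1-\eps)V_0$. We show that either case implies
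\begin{equation}\label{eq:goal}
V_0\,I(\eps)\le n\log n+Cn\log L.
\end{equation}

Put $\kappa=1/(nL^2)$ and $K=(1\pm2\kappa)K_0$, with the plus sign in the upper case. Then $V=V_0+O(n/L)$. Condition $\Lambda$ on the bad event and on having no nonzero vector in $\kappa(K_0-K_0)$ or $2\cD(\rho)$. The second condition fails with probability at most $e^{-n}$. Choose a bad $x$ measurably and set $\Xi=\Lambda-x\pm\kappa Y_0$, with $Y_0$ uniform in $K_0$. By convexity,
\begin{equation}\label{eq:bad}
|\Xi\cap(1+\kappa)K_0|\ge(1+\eps)V_0
\qquad\text{or}\qquad
|\Xi\cap(1-\kappa)K_0|\le(1-\eps)V_0,
\end{equation}
respectively.

The set $\Xi+\Xi$ has at most one point $z$ in $\cD(\rho)$. Fix a unit vector $e\in H^\perp$. After conditioning on a further event of probability at least $e^{-3L^4}$, one of the following holds almost surely:
\begin{enumerate}
\item[(1)] there is no such $z$;
\item[(2)] $z$ exists and $|\langle z,e\rangle/2-t_0|<e^{-L^4}$, for a fixed number $t_0$.
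\end{enumerate}
Call the resulting law $\nu_0$. Its lattice marginal has density at most $e^{n^{1/20}}$, and its own density is at most $e^{n^{1/20}}\kappa^{-n}$. In particular $\Ent\nu_0\le n\log n+3n\log L$.

In case (1), apply Proposition~\ref{prop:flow} with $T=\{|\bar y|\le1\}$ and $E_*=0$. In case (2), apply it to each of
\[
T^\pm=\{|\bar y|\le1,\ \pm(\langle y_v,e\rangle-t_0)\ge e^{-L^4}\}
\]
with $E_*=\frac12n\log n-Cn\log L$, and add the two inequalities. This is permitted because $z_v\notin T^\pm+T^\pm$. In both cases the points of $K$ whose vertical part is omitted have volume at most $e^{-L^3}$, by concentration and the bound on one-dimensional isotropic densities. By \eqref{eq:small}, at most $n/L$ points of $\Xi$ lie there. Writing $U_*$ for $U$ in case (1) and for the sum of the two functionals in case (2), we have
\begin{equation}\label{eq:Ustar}
\E_{\nu_0}U_*\le\lambda V_0+n\log n+Cn\log L.
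\end{equation}

For $\Sigma=n^{-40}\Id$, both $G$ and $-G$ lie in $\kappa K_0$ with probability at least $1-e^{-n^3}$. Put $\theta=\log(1+\eps)$.

In the upper case take $\lambda=\eps$. Then $w\ge\theta-2e^{-n^3}$ at the points of $(1+\kappa)K_0$ that are not omitted. The function $MS/(M+S)$ is increasing and subadditive, and $V_0^2/M\le n/L$. So \eqref{eq:bad} gives $\E U_*\ge\theta(1+\eps)V_0-O(n/L)$. Comparing with \eqref{eq:Ustar} gives \eqref{eq:goal}.

In the lower case take $\lambda=-\eps/(1+\eps)$. Then $w\le\theta$ everywhere, and $\Omega\subseteq(1-\kappa)K_0$. By \eqref{eq:bad} and Lemma~\ref{lem:tail}, $\E U_*\ge-\theta(1-\eps)V_0-1$. This gives \eqref{eq:goal} again, since
\[
\frac\eps{1+\eps}-(1-\eps)\theta-I(\eps)=2(\sinh\theta-\theta)\ge0.
\]

Let $V_1$ be the right side of \eqref{eq:main}, with $C$ so large that \eqref{eq:goal} fails at $V_1$. Then $2V_1\le nL$. A body with volume between $V_1$ and $e^{n^{1/25}}$ can be cut into disjoint convex slabs with volumes in $[V_1,2V_1]$. A union bound over the slabs gives failure probability at most $2\exp(n^{1/25}-n^{1/21})$. For larger volumes, apply \cite[Theorem 1.2]{ORW}, as quoted in the table, with $\Delta=\exp(-n^{1/30})$. This proves Theorem~\ref{thm:upper}.\qed

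\section{Proof of the lower bound for the cube}\label{sec:lower}

We use a second moment argument over one random shear, and then Gaussian concentration. Constants may depend on $\eps$ and $\gamma$. Stacking copies of the cube and applying a linear map, we may assume $V=\vol(K)\ge n$. Choose $\eps'>\eps$ and $\beta>0$ with $(1-\gamma)I(\eps')/I(\eps)<1-3\beta$. It suffices to find, with probability $1-o(1)$, at least $(1+\eps'-o(1))V$ lattice points in a translate of a fixed dilate of $K$ of volume $(1+o(1))V$. We may then apply this to a slightly smaller cube.

Use coordinates in which $K=[-\frac12,\frac12]^n$, keeping the normalization $\vol(K)=V$. Put
\[
L=(\log n)^{100},\qquad k=\lfloor(1-\beta)n\rfloor,\qquad\omega=\log\log n,\qquad\tau=\omega/n.
\]
Let $\bar y$ now be the vector of the last $n-k$ coordinates of $y$, divided by $\sqrt{(n-k)/12}$. Take independent standard Gaussian vectors $A_1,\dots,A_k$, independent of $\Xi\sim\mu$. The shear $y_i\mapsto y_i+\tau\langle A_i,\bar y\rangle$, $i\le k$, preserves $\mu$, so we may work with the image of $\Xi$.

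\textbf{Trials.} Let $f(y)=\Pr(y+\tau G\in K)$, with $G$ standard Gaussian in the first $k$ coordinates. A one-dimensional computation gives $\int f^2\le Ve^{-c\omega}$ and $\int f\log(1/f)\le C\omega V$. Put $K^+=(1+\tau\log n)K$, so that $\vol K^+\le e^L$, and put
\[
\mathcal C=\{y\in K^+:e^{-\omega^2}\le f(y)\le1/\omega\}.
\]
Then $\int_{\mathcal C}f=(1-o(1))V$. Say that $y\in\mathcal C$ has a \emph{contact} in row $i\le k$ if $|y_i|\ge\frac12-\tau L^2$. The points with a contact in a given row have volume at most $Ce^{\omega^2}V\tau L^2=n^{o(1)}$.

A volume argument gives a set $\mathcal X\subseteq[0,n^{-\beta}]^k$ of $\lceil n^{(1-2\beta)n}\rceil$ points that are $L^5$-separated in $\ell_1$. For $x\in\mathcal X$, start with $(\Xi-x)\cap\mathcal C$ and delete each point having a contact in a row with more than $n^{\beta/10}$ contacts. Call the remaining points the \emph{candidates} of $x$. By the Siegel--Rogers formula for pairs, the expected number deleted is $o(n)$, and the sum of $f$ over the candidates is $(1+o(1))V$ with probability $1-o(1)$. Call $x$ \emph{typical} when this holds.

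With probability $1-o(1)$ we have all of the following.
\begin{enumerate}
\item[(a)] At least half the points of $\mathcal X$ are typical.
\item[(b)] For the points of $\Xi$ that give a candidate of some $x$, the Gram matrix of the vectors $\bar y$ is within $n^{-\beta/3}$ of the identity in every entry.
\item[(c)] Distinct $x,x'\in\mathcal X$ have at most $n/L$ common points of $\Xi$ among their candidates.
\item[(d)] For each $x$, at most $n/L$ candidates have $\max_i|\langle A_i,\bar y\rangle|\ge L^2$.
\end{enumerate}
Here (a) is Markov's inequality. For (b), all these points lie in a box of volume $\exp(O(n^{1-\beta}))$. By Hoeffding's inequality, the proportion of offending points or pairs in that box is at most $\exp(-cn^{1-2\beta/3})$. For (c), the set $(K^++x)\cap(K^++x')$ has volume at most $e^{L-L^5/2}$. For (d), fix $A$ with all $|A_i|\le2\sqrt{n-k}$; Hoeffding's inequality bounds the relevant volume by $e^{2L-cL^4}$. Both now follow from \eqref{eq:small} and a union bound. The exceptional event of Lemma~\ref{lem:rank} is the same for all translates of $K^+$.

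\textbf{The second moment.} Fix $\Xi$ satisfying (a)--(c). A candidate $y$ \emph{succeeds} if $|y_i+\tau\langle A_i,\bar y\rangle|\le\frac12$ at each of its contacts. For typical $x$, let $E_x$ be the event that at least $(1+\eps')V$ of its candidates succeed.

Consider one trial, or two trials with the common points deleted from the second. There are at most $2n^{1+\beta/10}$ contacts. By (b), the corresponding variables $\langle A_i,\bar y\rangle$ have covariance within $2n^{\beta/10-\beta/3}$ of the identity in operator norm. Where their squared length is at most $n^{1+\beta/9}$, their density is within a factor $\exp(O(n^{1-\beta/10}))$ of the standard one. The complement has probability at most $\exp(-n^{1+\beta/10})$ under both laws.

Under the standard law the successes are independent, with probabilities $(1+o(1))f(y)=o(1)$. Let $p_x$ be the optimal Chernoff bound for $E_x$ in this model. Then $p_x=e^{-(I(\eps')+o(1))V}\ge n^{-(1-3\beta)n}$. The optimal tilt is bounded, so lowering the target by $n/L$ costs a factor $e^{O(n/L)}$. Tilting and Chebyshev's inequality show that $p_x$ is accurate up to a factor $e^{O(\sqrt V)}$. With (c), this gives
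\[
\Pr(E_x)=p_xe^{O(n/L)},\qquad\Pr(E_x\cap E_{x'})\le p_xp_{x'}e^{O(n/L)}\quad(x\ne x').
\]
Apply the second moment inequality to $\sum_x\mathbf 1_{E_x}/p_x$. Since $p_x|\mathcal X|\ge1$, we obtain $\Pr(\bigcup_xE_x)\ge e^{-O(n/L)}$.

\textbf{Concentration.} By Gaussian isoperimetry, with probability $1-o(1)$ the array $A$ is within Euclidean distance $O(\sqrt{n/L})$ of some $A'\in E_x$, for some typical $x$. The covariance bound above gives
\[
\sum_{\text{contacts }(y,i)\text{ of }x}\langle A_i-A_i',\bar y\rangle^2=O(n/L).
\]
So only $O(n/\sqrt L)$ of these terms exceed $L^{-1/2}$. Discard the candidates involved and those in (d). At least $(1+\eps')V-o(n)$ points remain that succeed for $A'$, and the shear $A$ sends all of them into $(1+2\tau L^{-1/4})K+x$. This cube has volume $(1+o(1))V$, which proves Theorem~\ref{thm:lower}.\qed

\end{document}
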